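# Exact multi-energy statistics and resonances of wires with white noise potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the joint law, at any finite set of real or complex energies, of the Weyl function of the half-line Schrödinger operator with Gaussian white noise potential. This is the stationary law of several Riccati diffusions driven by one Brownian motion. The case of one real energy was solved by Frisch and Lloyd (1960) and Halperin (1965). For several energies, or one complex energy, the law was to our knowledge available only in asymptotic regimes. We show that it has an elementary density, built from the Loewner matrix of the data, for every strength of disorder and any number of channels.

This gives the exact laws of the reflection matrix of an absorbing wire and of the Wigner–Smith time delay matrix. For one channel, we also obtain all correlation functions of the resonances of the semi-infinite wire.

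## 1. Introduction

The Schrödinger operator with white noise potential is the basic continuous model of a disordered wire. Its density of states was computed in the 1960s by Frisch and Lloyd [10] and Halperin [15], using the fact that the logarithmic derivative of a solution is a Markov process. The monographs [20] and [9] describe the later developments in solid state physics and in wave propagation. Absorption, time delay, spectral correlations and resonances all involve several energies in the same potential, or a complex energy. They lead to degenerate Fokker–Planck equations in several variables, which are traditionally treated by averaging over a fast phase in the limit of weak disorder. Our purpose is to find the stationary solutions of these equations exactly.

Fix a number of channels $N\ge1$, a disorder strength $D>0$ and $\beta\in\{1,2\}$. Let $\mathcal H$ be the space of $N\times N$ real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrices, with inner product $\operatorname{tr}(XY)$, and put
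$$c:=\beta(N-1)+2 .$$
Let $B$ be a Brownian motion in $\mathcal H$ with generator $D\Delta$. We consider the equation
$$-\Psi''+B'\Psi=z\Psi,\qquad x\ge0,\qquad z=E+i\eta . \tag{1}$$
For $N=1$, the potential $B'$ has covariance $2D\delta(x-y)$.

For $z$ in the upper half-plane $\mathbb C_+$, there is exactly one square integrable matrix solution with $\Psi(0)=I$. The *Weyl function* is $m(z):=\Psi'(0)$. We write
$$m(z)=A(z)+i\eta\,T(z),\qquad A(z),T(z)\in\mathcal H .$$
We shall see that, for fixed $E\in\mathbb R$, the limits $A(E)$ and $T(E)$ as $\eta\downarrow0$ exist almost surely, and that $m'(E+i\eta)\to T(E)$.

Attach a lead without potential on $x<0$. A wave $e^{ikx}$ is then reflected with amplitude
$$R(k)=\big(ik-m(k^2)\big)\big(ik+m(k^2)\big)^{-1}.$$
A wavenumber in the quadrant $\mathcal Q:=\{\kappa+iy:\kappa,y>0\}$ describes uniform absorption. At a real energy $E=k^2>0$, the Wigner–Smith matrix is
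$$Q(E):=-iR^{-1}\frac{dR}{dz}\Big|_{z=E+i0}=2k\,(A-ik)^{-1}\Big(T-\frac{A}{2E}\Big)(A+ik)^{-1}.$$

As the wire is extended to the left, the matrices $m(z_1),\dots,m(z_n)$ evolve according to the Riccati equations
$$dY_j=(z_j+Y_j^2)\,dt+dW,\qquad j=1,\dots,n, \tag{2}$$
all driven by the same copy $W$ of $B$. The problem is to find the stationary law of this system. For $N=n=1$ and $z=E$ real, the classical answer is that $A(E)$ has density
$$a\longmapsto\frac{\mathcal N(E)}{D}\int_0^\infty \exp\Big(-\frac1D\Big(pa^2+p^2a+\frac{p^3}3+Ep\Big)\Big)\,dp, \tag{3}$$
where $\mathcal N$ is the integrated density of states.

### 1.1. Main results

Let $z_j=E_j+i\eta_j$, $1\le j\le n$, be distinct points with $\eta_j\geq0$. Given $(A_j,T_j)_{j\le n}\in\mathcal H^{2n}$, put $m_j=A_j+i\eta_jT_j$. The *Loewner matrix* $L$ is the Hermitian $nN\times nN$ matrix with blocks
$$L_{jj}=T_j,\qquad L_{jl}=\frac{m_l-m_j^*}{z_l-\bar z_j}\quad(j\ne l).$$
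When $\eta_j>0$, the second formula also holds for $l=j$. Introduce the block rows $\mathbf e=(I,\dots,I)$ and $\mathbf m=(m_1,\dots,m_n)$, and let $Z=\operatorname{diag}(z_1I,\dots,z_nI)$. On the open set $\Omega:=\{L>0\}$, we put $K=L^{-1}$ and define the $N\times N$ matrices
$$P=\mathbf eK\mathbf e^*,\qquad \alpha=\mathbf mK\mathbf e^*,\qquad \Gamma=\mathbf mK\mathbf m^*,\qquad \delta=\mathbf eZK\mathbf e^* .$$
Finally, set
$$F:=\operatorname{Re}\operatorname{tr}\Big(\Gamma+\delta+\alpha P+\frac{P^3}{3}\Big),\qquad
\mathcal Z(z):=\sqrt{\pi D}\int_0^\infty \exp\Big(-\frac1D\Big(\frac{p^3}{12}+Ep+\frac{\eta^2}{p}\Big)\Big)\frac{dp}{\sqrt p}.$$
Integrating (3) gives Halperin's formula $\mathcal Z(E)=D/\mathcal N(E)$.

**Theorem 1.** *For all $N$, $\beta$, $D$ and all distinct $z_1,\dots,z_n$ in the closed upper half-plane, the law of $(A(z_j),T(z_j))_{j\le n}$ is*
$$\frac1C\,(\det L)^{-c}\,e^{-F/D}\,\mathbf 1_{\{L>0\}}\prod_{j=1}^n dA_j\,dT_j , \tag{4}$$
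*where $C\in(0,\infty)$ is the normalising constant. For $N=1$,*
$$C=\prod_{j=1}^n\mathcal Z(z_j)\prod_{j<l}\Big|\frac{z_l-\bar z_j}{z_l-z_j}\Big|^2 . \tag{5}$$

At one energy, the formula takes the following form, which determines the laws of $R(k)$ and $Q(E)$.

**Corollary 1.** *For $z=E+i\eta$ with $\eta\ge0$, the pair $(A,P)=(A(z),T(z)^{-1})$ has density proportional to*
$$\exp\Big(-\frac1D\operatorname{tr}\Big(P\Big(A+\frac P2\Big)^2+\frac{P^3}{12}+EP+\eta^2P^{-1}\Big)\Big)\mathbf 1_{\{P>0\}} \tag{6}$$
*with respect to $dA\,dP$. The eigenvalues of $P$ have density proportional to*
$$\prod_{j<l}\frac{|p_j-p_l|^\beta}{(p_j+p_l)^{\beta/2}}\prod_{j=1}^N p_j^{-1/2}\exp\Big(-\frac1D\Big(\frac{p_j^3}{12}+Ep_j+\frac{\eta^2}{p_j}\Big)\Big). \tag{7}$$

Comparing (6) with (3) shows that the integration variable in the classical formula is $1/m'(E)$.

We now take $N=1$ and close the wire by a Dirichlet condition at $x=\ell$. A *resonance* is a wavenumber $k$ with $\operatorname{Im}k<0$ for which a non-zero solution at energy $k^2$ vanishes at $\ell$ and is proportional to $e^{-ikx}$ in the lead. Resonances are symmetric about the imaginary axis, and we consider those off this axis. They are encoded by
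$$\Xi_\ell:=\{k\in\mathcal Q:\ \bar k\text{ is a resonance}\}.$$

**Theorem 2.** *Let $N=1$. Almost surely, $\Xi_\ell$ converges vaguely in $\mathcal Q$, as $\ell\to\infty$, to the zero set $\Xi$ of $R$. The point process $\Xi$ is simple, and its correlation functions with respect to planar Lebesgue measure are*
$$\rho_n(k_1,\dots,k_n)=\prod_{j=1}^n\omega(k_j)\prod_{j<l}\Big|\frac{(k_j-k_l)(k_j+\bar k_l)}{(k_j+k_l)(k_j-\bar k_l)}\Big|^2\;\mathbb E\prod_{j=1}^n|R(k_j)|^2, \tag{8}$$
*where, for $k=\kappa+iy$,*
$$\omega(k)=\frac{2\kappa}{y\,\mathcal Z(k^2)}\exp\Big(-\frac{4\operatorname{Im}(k^3)}{3D}\Big).$$
*In particular, writing $k^2=E+i\eta$, the density of resonances is*
$$\rho_1(k)=\frac{\omega(k)}{\mathcal Z(k^2)}\int_0^\infty\!\!\int_{\mathbb R}\frac{(a+y)^2+(\eta/p-\kappa)^2}{(a-y)^2+(\eta/p+\kappa)^2}\;e^{-\frac1D\left(p(a+p/2)^2+p^3/12+Ep+\eta^2/p\right)}\,da\,dp, \tag{9}$$
*and $y\,\rho_1(\kappa+iy)\to2\kappa\,\mathcal N(\kappa^2)/D$ as $y\downarrow0$, for every $\kappa>0$.*

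By Theorem 1, the expectation in (8) is an explicit $2n$-dimensional integral.

### 1.2. Outline of proof

The noise in (2) shifts all the $m_j$ by the same element of $\mathcal H$, and such a shift leaves $L$ unchanged. Hence $L$ satisfies an ordinary linear differential equation along the flow. From this equation we deduce that the drift decreases $F$ at a rate equal to the squared gradient of $F$ in the direction of the noise. The factor $(\det L)^{-c}$ absorbs the remaining terms of the Fokker–Planck equation.

To identify this solution with the law of the Weyl function, we use time reversal to show that it defines a subinvariant measure. Since the flow forgets its initial condition, a locally finite subinvariant measure must be a multiple of the stationary law. No integrability estimate near $\partial\Omega$ is needed. Real energies are then reached by a monotone limit.

For one channel, a Schur complement splits (4) into a one-energy factor and a copy of (4) with one energy fewer. As a consequence, conditioning $R$ to vanish at a point multiplies it by a deterministic rational function. Theorem 2 follows from this by a Kac–Rice argument.

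Section 2.1 constructs the Weyl function and the flow. Sections 2.2 and 2.3 treat complex energies, and Section 2.4 contains the factorisation. The theorems are proved in Sections 2.5 and 2.6. Two algebraic computations are given in the Appendix.

### 1.3. Related works on reflection by disordered wires

Two-energy equations already appear in Halperin's paper [15]. For weak disorder, correlations between nearby energies are described by the theory of Berezinskii [4] and by phase averaging; see [20, 9]. Dumaz and Labbé [7] use the coupled diffusions (2) asymptotically in their study of localisation. Allez and Dumaz [1] study the matrix diffusion at one real energy.

The law of the reflectance of a weakly disordered absorbing medium goes back to Kohler and Papanicolaou [17]. Its multichannel version is described by a Laguerre ensemble [3, 5]. In the same regime, the time delay was studied in [8, 6] for one channel and in [2, 14] for several. Formally, these Laguerre laws arise from (6) by discarding the terms $P^2A+P^3/3$ in the exponent. The closest exact result that we know at a complex spectral parameter is that of Marklof, Tourigny and Wołowski [21]. It concerns a different model, continued fractions with gamma distributed entries, at a single value of the parameter.

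The law $1/y$ for narrow resonances was derived for disordered chains by Kunz and Shapiro [19], and Klopp [16] proved limit theorems for the resonances of long discrete samples. For white noise, Fyodorov and Meibohm [11] relate the density of resonances to the reflectance at complex energies and evaluate it asymptotically, notably for weak disorder. Kozhan [18] computed the joint law of the resonances of Gaussian random matrices coupled to a discrete lead.

The transformation in Section 2.4 is a step of Nevanlinna's interpolation algorithm, and it corresponds to a double commutation of the operator; compare [12]. Its invariance property is analogous to the Brownian Burke theorem of O'Connell and Yor [22]. The idea of computing correlations of zeros by turning conditioning into multiplication by a Blaschke factor is due to Peres and Virág [23].

## 2. Riccati flows and their invariant measures

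Throughout, $\operatorname{Im}X=(X-X^*)/2i$. Until Section 2.5, all energies lie in $\mathbb C_+$. We then use $(m_1,\dots,m_n)\in\mathcal H_{\mathbb C}^n$ as coordinates, where $\mathcal H_{\mathbb C}=\mathcal H+i\mathcal H$. They are related to $(A_j,T_j)_{j\le n}$ by a linear isomorphism.

### 2.1. The Weyl function and the flow

Equation (1) is understood pathwise, as the linear system
$$\Psi'=B\Psi+\chi,\qquad \chi'=-z\Psi-B\Psi' . \tag{10}$$
Its solutions $\Psi$ are unchanged if a constant is added to $B$. For solutions $\Psi_j,\Psi_l$ at energies $z_j,z_l$, differentiating $\Psi_j^*\chi_l-\chi_j^*\Psi_l$ gives Green's formula
$$\big(\Psi_j^*\Psi_l'-\Psi_j'^*\Psi_l\big)'=-(z_l-\bar z_j)\,\Psi_j^*\Psi_l . \tag{11}$$

Let $\Phi,\Theta$ be the solutions with $\Phi(0)=\Theta'(0)=I$ and $\Phi'(0)=\Theta(0)=0$. The Weyl discs
$$\mathcal W_\ell(z):=\Big\{X\in\mathbb C^{N\times N}:\ \eta\int_0^\ell(\Phi+\Theta X)^*(\Phi+\Theta X)\,dx\le\operatorname{Im}X\Big\}$$
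are closed and decrease with $\ell$.

Suppose that a solution has $(\Psi(\ell),\Psi'(\ell))$ equal to $(0,I)$, or to $(I,X)$ with $\operatorname{Im}X>0$. By (11),
$$\operatorname{Im}(\Psi^*\Psi')(x)\ge\eta\int_x^\ell\Psi^*\Psi>0,\qquad x<\ell .$$
Thus $\Psi(x)$ is invertible for $x<\ell$, and
$$\Psi'(0)\Psi(0)^{-1}\in\mathcal W_\ell(z). \tag{12}$$
We write $m_\ell^{\rm Dir}(z)$ for this matrix in the case $(0,I)$.

The first lemma is Weyl's classical limit point argument. We give the details because the potential is a distribution.

**Lemma 1.** *Almost surely, for every $z\in\mathbb C_+$, the discs $\mathcal W_\ell(z)$ shrink to one point $m(z)$, and $\Phi+\Theta m(z)$ is the only square integrable solution equal to $I$ at $0$. Moreover, $m_\ell^{\rm Dir}\to m$ locally uniformly. For distinct $z_1,\dots,z_n$, the Loewner matrix of $(m(z_j))_{j\le n}$ satisfies*
$$L\ \ge\ \Big(\int_0^1\Psi_j^*\Psi_l\,dx\Big)_{j,l}>0, \tag{13}$$
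*where $\Psi_j=\Phi+\Theta m(z_j)$ is taken at energy $z_j$.*

*Proof.* Call an integer $r\ge1$ good if $\|B_x-B_r\|\le1$ on $[r,r+1]$. Almost surely there are infinitely many good integers. For each $z$ there is $\gamma>0$ such that, for every good $r$ and every vector solution $\theta$,
$$\int_r^{r+1}|\theta|^2\ge\gamma\big(|\theta(r)|^2+|\theta'(r)|^2\big).$$
Otherwise there would be solutions $(\theta_q,\chi_q)$ of systems (10) on $[0,1]$, with coefficients $\|B^{(q)}\|\le1$ and initial data of norm one, such that $\theta_q\to0$ in $L^2$. By Grönwall's lemma and the Arzelà–Ascoli theorem, a subsequence would converge uniformly to some $(0,\chi)$. The integrated first equation of (10) would force $\chi=0$, contradicting the normalisation.

Take $\theta=\Theta v$ with $v\neq0$. By (11), $|\theta(r)||\theta'(r)|\ge\eta\int_0^1|\theta|^2>0$ for all $r\geq1$. Hence $\theta\notin L^2$. By monotonicity and compactness of the unit sphere, the smallest eigenvalue of $\int_0^\ell\Theta^*\Theta$ tends to infinity.

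The set $\mathcal W_1(z)$ is bounded, locally uniformly in $z$, because the trace of its defining inequality bounds a coercive quadratic function of $X$ by a linear one. Therefore $\int_0^\ell\|\Theta(X-X')\|^2$ is bounded uniformly over $\ell\ge1$ and $X,X'\in\mathcal W_\ell(z)$. It follows that these non-empty compact discs shrink to a point $m(z)$. The corresponding solution is square integrable, and it is unique because $\Theta v\notin L^2$. Vitali's theorem gives the locally uniform convergence.

By (11), the Loewner matrix of $(m_\ell^{\rm Dir}(z_j))_j$ is the Gram matrix on $[0,\ell]$ of the solutions $\Phi+\Theta m_\ell^{\rm Dir}(z_j)$. Restricting the integral to $[0,1]$ and letting $\ell\to\infty$ gives the first inequality in (13).

Finally, suppose that vector solutions $\psi_j$ at the energies $z_j$ satisfy $\sum_j\psi_j=0$ on $[0,1]$. Repeated use of (10) gives $\sum_jz_j^q\psi_j=0$ for all $q\ge0$, so every $\psi_j$ vanishes. This is the second inequality. ∎

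Let $b(\mathbf m):=(z_j+m_j^2)_{j\le n}$ be the drift in (2). A dot will denote differentiation along $b$. With $M=\operatorname{diag}(m_1,\dots,m_n)$, the definition of $L$ and the identity $m_l^2-m_j^{*2}=m_j^*(m_l-m_j^*)+(m_l-m_j^*)m_l$ give
$$LZ-Z^*L=\mathbf e^*\mathbf m-\mathbf m^*\mathbf e,\qquad \dot L=\mathbf e^*\mathbf e+M^*L+LM . \tag{14}$$

**Lemma 2.** *For every $\mathbf x\in\Omega$, the solution $Y^{\mathbf x}$ of (2) started at $\mathbf x$ exists for all times and stays in $\Omega$. As $t\to\infty$, $Y^{\mathbf x}_t$ converges in law to $(m(z_j))_{j\le n}$.*

*Proof.* Note that $\operatorname{Im}x_j>0$. Let $\Psi_j$ be the solution with $(\Psi_j(t),\Psi_j'(t))=(I,x_j)$. It is invertible on $[0,t]$. By (10), $X_j=\Psi_j'\Psi_j^{-1}$ satisfies $(X_j-B)'=-z_j-X_j^2$. Thus $s\mapsto X_j(t-s)$ solves (2) on $[0,t]$ with $W_s=B_{t-s}-B_t$. This proves global existence, and the convergence follows from (12) and Lemma 1.

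By uniqueness, the solution stays in $\mathcal H_{\mathbb C}^n$; in particular, $m(z)\in\mathcal H_{\mathbb C}$. The noise cancels in $L$, so $L_t=L(Y_t^{\mathbf x})$ solves the second equation in (14). If $dU/dt=-MU$ and $U_0=I$, then
$$\frac{d}{dt}(U^*LU)=U^*\mathbf e^*\mathbf eU\ge0 .$$
Hence $L_t>0$. ∎

### 2.2. Properties of $F$ under the flow

**Lemma 3.** *On $\Omega$, the matrices $P$ and $G:=P^2+\alpha+\alpha^*$ belong to $\mathcal H$. For $S\in\mathcal H$,*
$$F(\mathbf m+S\mathbf e)=F(\mathbf m)+\operatorname{tr}(SG)+\operatorname{tr}(SPS). \tag{15}$$
*Moreover,*
$$\dot P=-G,\qquad \dot F=-\operatorname{tr}G^2 . \tag{16}$$

*Proof.* The shift by $S\mathbf e$ does not change $L$, $P$ or $\delta$. It replaces $\alpha$ by $\alpha+SP$ and $\Gamma$ by $\Gamma+S\alpha^*+\alpha S+SPS$. This gives (15). Equation (16) is proved in the Appendix.

Both $P$ and $G$ are Hermitian, so it remains to show that they are real when $\beta=1$. In that case each $m_j$ is symmetric. Let $U_1,\dots,U_n$ be the blocks of $K\mathbf e^*$, so that $\sum_lL_{jl}U_l=I$ and $P=\sum_lU_l$. Put
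$$d(\lambda)=\sum_l\frac{U_l}{\lambda-z_l},\qquad \nu(\lambda)=I+\sum_l\frac{m_lU_l}{\lambda-z_l},\qquad J=d^{\mathsf T}\nu-\nu^{\mathsf T}d .$$
We have
$$\nu(\bar z_j)-m_j^*d(\bar z_j)=I-\sum_lL_{jl}U_l=0 .$$
By symmetry of $m_j$, the function $J$ therefore vanishes at each $\bar z_j$. Its double poles cancel for the same reason, and $\lambda J(\lambda)\to P^{\mathsf T}-P$ at infinity.

Thus $J(\lambda)\prod_l(\lambda-z_l)$ is a polynomial of degree at most $n-1$ with $n$ zeros. So $J=0$ and $P^{\mathsf T}=P$. Hence $P$ is real throughout $\Omega$, and so is $G=-\dot P$. ∎

Let $(S_a)$ be an orthonormal basis of $\mathcal H$. Let $\Delta_0$ be the sum of the second derivatives in the directions $S_a\mathbf e$. The generator of (2) is $D\Delta_0+b\cdot\nabla$.

**Proposition 1.** *The function $\varrho=(\det L)^{-c}e^{-F/D}$ satisfies $D\Delta_0\varrho-\operatorname{div}(b\varrho)=0$ on $\Omega$.*

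*Proof.* Using the standard basis, one finds $\sum_aS_a^2=(c/2)I$. Since $\det L$ is constant in the directions $S_a\mathbf e$ and $G\in\mathcal H$, equation (15) gives
$$\frac{D\Delta_0\varrho}{\varrho}=\frac{\operatorname{tr}G^2}{D}-c\operatorname{tr}P .$$

Put $\sigma=\sum_j\operatorname{tr}(m_j+m_j^*)$. By (14), the derivative of $\log\det L$ along $b$ is $\operatorname{tr}P+\sigma$. With (16), this yields
$$\frac{b\cdot\nabla\varrho}{\varrho}=\frac{\operatorname{tr}G^2}{D}-c\operatorname{tr}P-c\sigma .$$

Finally, $b$ is holomorphic. The complex trace of $X\mapsto m_jX+Xm_j$ on $\mathcal H_{\mathbb C}$ is $2\sum_a\operatorname{tr}(m_jS_a^2)=c\operatorname{tr}m_j$. The real divergence is twice the real part of the complex one, so $\operatorname{div}b=c\sigma$. Subtracting the last two expressions from the first gives zero. ∎

### 2.3. Joint law at complex energies

**Proposition 2.** *Formula (4) holds when $z_1,\dots,z_n\in\mathbb C_+$.*

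*Proof.* Let $\mu$ be the measure with density $\varrho$ on $\Omega$, and let $\pi$ be the law of $(m(z_j))_{j\le n}$. By (13), $\pi(\Omega)=1$.

Fix $t>0$ and a non-negative $g\in C_c(\Omega)$. For each realisation of $W$, the map $\mathbf x\mapsto Y_t^{\mathbf x}$ is a diffeomorphism of $\Omega$ onto an open subset of $\Omega$. Its Jacobian is $\exp\int_0^t\operatorname{div}b(Y_s^{\mathbf x})\,ds$. To invert it at $\mathbf y\in\Omega$, solve
$$X_s=\mathbf y+(W_{t-s}-W_t)\mathbf e-\int_0^sb(X_r)\,dr$$
up to its lifetime $\zeta$ in $\Omega$. The point $\mathbf y$ is in the image exactly when $\zeta>t$, and its preimage is then $X_t$. A change of variables and Tonelli's theorem give
$$\int\mathbb E\,g(Y_t^{\mathbf x})\,\mu(d\mathbf x)=\int g(\mathbf y)\,\mathbb E\Big[\varrho(X_t)\,e^{-\int_0^t\operatorname{div}b(X_s)ds};\ \zeta>t\Big]d\mathbf y .$$

The process $X$ has generator $D\Delta_0-b\cdot\nabla$. By Proposition 1 and Itô's formula,
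$$\varrho(X_s)\exp\Big(-\int_0^s\operatorname{div}b(X_r)\,dr\Big)$$
is a non-negative local martingale before $\zeta$. Stop it on leaving compact sets that exhaust $\Omega$. Fatou's lemma then bounds the last expectation by $\varrho(\mathbf y)$. Thus
$$\int\mathbb E\,g(Y_t^{\mathbf x})\,\mu(d\mathbf x)\le\mu(g)<\infty .$$

Letting $t\to\infty$, Lemma 2 and Fatou's lemma give $\mu(\Omega)\,\pi(g)\le\mu(g)$. Choosing $g$ with $\pi(g)>0$ shows that $\mu(\Omega)<\infty$. The probability measure $\mu/\mu(\Omega)$ therefore dominates $\pi$, so the two are equal. ∎

**Remark 1.** For $n=1$ we have $K=P=T^{-1}$ and $m=A+i\eta P^{-1}$. Hence $\Gamma=APA+\eta^2P^{-1}$, and
$$F=\operatorname{tr}\big(PA^2+P^2A+P^3/3+EP+\eta^2P^{-1}\big).$$
This is the trace in (6). The Jacobian of inversion on $\mathcal H$ is $dP=(\det T)^{-c}dT$, so (6) holds for $\eta>0$.

In an eigenbasis of $P$,
$$\operatorname{tr}(PS^2)=\sum_jp_jS_{jj}^2+\sum_{j<l}(p_j+p_l)|S_{jl}|^2 .$$
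Gaussian integration in $S=A+P/2$ and Weyl's integration formula give (7). For $N=1$, the total mass of (6) is $\mathcal Z(z)$.

### 2.4. Removing one energy

In this subsection $N=1$, so that $c=2$. For $z_0,w\in\mathbb C_+$, put $p=\operatorname{Im}z_0/\operatorname{Im}w$ and
$$\mathcal S_{z_0,w}(z,s):=w+\frac{(z-z_0)(s-w-p)}{z-\bar z_0+p(s-w-p)} . \tag{17}$$
The denominator has imaginary part $\operatorname{Im}z+p\operatorname{Im}s$, so (17) is analytic in $(z,s)\in\mathbb C_+^2$. It equals $w$ at $z=z_0$. For $z\ne z_0$, it is a Möbius transformation of $s$, with
$$\partial_s\mathcal S_{z_0,w}(z,s)=\frac{(z-z_0)(z-\bar z_0)}{(z-\bar z_0+p(s-w-p))^2}. \tag{18}$$

**Proposition 3.** *The function $\mathcal S_{z_0,w}$ maps $\mathbb C_+^2$ into $\mathbb C_+$. If $w$ has the law of $m(z_0)$ and $\widetilde m$ is an independent copy of $m$, then the function $z\mapsto\mathcal S_{z_0,w}(z,\widetilde m(z))$ has the law of $m$. Moreover, (5) holds for energies in $\mathbb C_+$.*

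*Proof.* Take distinct energies $z_0,\dots,z_n$ and values $m_0=w,m_1,\dots,m_n$, with Loewner matrix $L$. Then $L_{00}=1/p$. For $l\geq1$ put
$$h_l=pL_{0l},\qquad u_l=1-h_l,\qquad s_l=p+\frac{m_l-wh_l}{u_l}.$$
The last definition requires $u_l\neq0$, which excludes a null set. Solving for $m_l$ gives
$$m_l=\mathcal S_{z_0,w}(z_l,s_l),\qquad u_l=\frac{z_l-z_0}{z_l-\bar z_0+p(s_l-w-p)} .$$
In particular, every choice of $s_1,\dots,s_n\in\mathbb C_+$ arises in this way.

We use a tilde for the objects built from $(z_l,s_l)_{1\le l\le n}$. For $j,l\ge1$, expansion gives
$$\bar u_ju_l(s_l-\bar s_j)=(m_l-\bar m_j)-\bar h_j(m_l-\bar w)-h_l(w-\bar m_j)+\bar h_jh_l(w-\bar w).$$
The last three differences equal $(z_l-\bar z_0)h_l/p$, $(z_0-\bar z_j)\bar h_j/p$ and $(z_0-\bar z_0)/p$, respectively. Dividing by $z_l-\bar z_j$, we obtain
$$\bar u_j\widetilde L_{jl}u_l=L_{jl}-\bar h_jh_l/p . \tag{19}$$
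The right-hand side is the Schur complement of $L_{00}$ in $L$. Hence $L>0$ if and only if $\widetilde L>0$. The case $n=1$ proves the first assertion.

By (19) and (18),
$$\det L=\frac{\det\widetilde L}{p}\prod_l|u_l|^2,\qquad \frac{\partial m_l}{\partial s_l}=u_l^2\,\frac{z_l-\bar z_0}{z_l-z_0}.$$
In the Appendix we prove that
$$F=F_0+\widetilde F, \tag{20}$$
where $F_0$ is built from the single pair $(z_0,w)$. Consequently,
$$\frac{e^{-F/D}}{(\det L)^2}\prod_{l=0}^nd^2m_l=\prod_{l=1}^n\Big|\frac{z_l-\bar z_0}{z_l-z_0}\Big|^2\cdot p^2e^{-F_0/D}d^2w\cdot\frac{e^{-\widetilde F/D}}{(\det\widetilde L)^2}\prod_{l=1}^nd^2s_l .$$
By Proposition 2, this proves the second assertion for finite-dimensional distributions, which determine the law of an analytic function. Integrating the identity, and using $d^2m_l=\eta_l\,dA_l\,dT_l$ on both sides, gives (5) by induction. ∎

For $k_0\in\mathcal Q$, define
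$$\varphi_{k_0}(k):=\frac{(k-k_0)(k+\bar k_0)}{(k+k_0)(k-\bar k_0)} .$$

**Lemma 4.** *Let $k_0,k\in\mathcal Q$, $s\in\mathbb C_+$ and $s'=\mathcal S_{k_0^2,\,ik_0}(k^2,s)$. Then*
$$\frac{ik-s'}{ik+s'}=\varphi_{k_0}(k)\,\frac{ik-s}{ik+s}.$$

*Proof.* The case $k=k_0$ is immediate. Otherwise, note that $p=2\operatorname{Im}k_0$ and $w+p=i\bar k_0$. At $s=\pm ik$, the denominator in (17) equals $(\pm k-\bar k_0)(\pm k+k_0)$, and substitution shows that both points are fixed. By (18), the derivative at $ik$ is $\varphi_{k_0}(k)$. These data determine the Möbius transformation. ∎

### 2.5. Proof of Theorem 1 and Corollary 1

It remains to allow real energies. The function $m$ is analytic with positive imaginary part, so it has a Herglotz representation [13]. That is, there are a matrix $H\ge0$ and a non-negative matrix measure $\Sigma$ on $\mathbb R$ such that
$$T(z)=H+\int\frac{\Sigma(d\lambda)}{|\lambda-z|^2},\qquad m'(z)=H+\int\frac{\Sigma(d\lambda)}{(\lambda-z)^2}.$$
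Fix $E\in\mathbb R$. Then $T(E+i\eta)$ increases as $\eta\downarrow0$.

Expression (7) is integrable at $\eta=0$, because $|p_j-p_l|\le p_j+p_l$. By Remark 1 and monotone convergence, the law of $T(E+i\eta)^{-1}$ converges in total variation to a law carried by positive definite matrices. The increasing limit $T(E)$ is therefore almost surely finite. Dominated convergence now gives $m'(E+i\eta)\to T(E)$. In particular, $m(E+i\eta)$ converges to some $A(E)\in\mathcal H$.

Let $z_1,\dots,z_n$ be distinct points of the closed upper half-plane. Apply Proposition 2 to the points $z_j+i\varepsilon$, in the coordinates $(A_j,T_j)$. Write $\varrho_\varepsilon/C_\varepsilon$ for the resulting density, and $\varrho_0$ for the unnormalised density in (4).

The random vectors converge almost surely as $\varepsilon\downarrow0$. The first inequality in (13) passes to the limit, and the proof of the second applies to any distinct energies. Hence the limiting law $\pi$ is carried by the set $\Omega$ associated with $z_1,\dots,z_n$.

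On compact subsets of this set, $\varrho_\varepsilon\to\varrho_0$ uniformly. For non-negative $g\in C_c(\Omega)$, we therefore have
$$C_\varepsilon^{-1}\int g\varrho_\varepsilon\to\pi(g),\qquad \int g\varrho_\varepsilon\to\int g\varrho_0 .$$
Taking one $g$ with $\pi(g)>0$ shows that $C_\varepsilon\to C\in(0,\infty)$. Thus $\pi$ has density $\varrho_0/C$, which is (4). Formula (5) follows from Proposition 3 by continuity. The computation in Remark 1, which is also valid at $\eta=0$, gives Corollary 1. ∎

### 2.6. Proof of Theorem 2

Put $f(k)=m(k^2)-ik$, so that $\Xi$ is the zero set of $f$. Conjugating the boundary conditions shows that $\Xi_\ell$ is the zero set of $m^{\rm Dir}_\ell(k^2)-ik$.

By Corollary 1, $m(z)$ has the planar density
$$q_z(w)=\frac{p^2}{\eta\,\mathcal Z(z)}\,e^{-F_0/D},\qquad p=\frac{\eta}{\operatorname{Im}w}, \tag{21}$$
where $F_0$ is built from $(z,w)$. This density is bounded, locally uniformly in $z\in\mathbb C_+$, and has moments of all orders. In particular, $f\not\equiv0$ almost surely. Lemma 1 and Hurwitz's theorem give $\Xi_\ell\to\Xi$.

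*Simplicity.* Suppose that $f$ has a multiple zero in a given compact set, and that $|f''|\le M_0$ on a fixed neighbourhood of this set. Then $|f|\le M_0\varepsilon^2$ at one of $O(\varepsilon^{-2})$ points of a grid of mesh $\varepsilon$. By (21), this has probability $O(M_0^2\varepsilon^2)$. Letting $\varepsilon\to0$ and then $M_0\to\infty$ shows that all zeros are simple.

*Counting zeros.* Take disjoint small closed rectangles $U_1,\dots,U_n\subset\mathcal Q$ whose boundaries almost surely contain no zero. This excludes only countably many horizontal and vertical lines. Since $\Xi$ is simple, it suffices to verify (8) on products of such rectangles.

Let $N_j(v)$ count, with multiplicity, the solutions of $f=v$ in $U_j$. By Rouché's theorem, $N_j(v)\to N_j(0)$ almost surely as $v\to0$.

Enclose $U_j$ in a disc with centre $k_*$ whose double is relatively compact in $\mathcal Q$. By the Schwarz–Pick lemma, $|f|\le C'(1+|m(k_*^2)|)$ on the double disc, with $C'$ deterministic. Jensen's formula then gives, for $|v|\le1$,
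$$N_j(v)\log2\le\log\frac{1+C'(1+|m(k_*^2)|)}{|f(k_*)-v|}.$$
By (21), every moment of the right-hand side is bounded uniformly in $v$. Hence $\mathbb E\prod_jN_j(v_j)$ is continuous at $\mathbf v=0$.

For measurable $g\geq0$, the area formula gives
$$\int g(\mathbf v)\,\mathbb E\prod_jN_j(v_j)\,d\mathbf v=\int_{\prod_jU_j}\mathbb E\Big[g\big(f(k_1),\dots,f(k_n)\big)\prod_j|f'(k_j)|^2\Big]d\mathbf k . \tag{22}$$

*Conditioning.* Put $z_j=k_j^2$. By $n$ applications of Proposition 3, $m$ has the law of
$$m_{\mathbf w}(z):=\mathcal S_{z_1,w_1}(z,\cdot)\circ\dots\circ\mathcal S_{z_n,w_n}(z,\cdot)\,\big(\widetilde m(z)\big).$$
Here $w_1,\dots,w_n,\widetilde m$ are independent, $w_j$ has density $q_{z_j}$, and $\widetilde m$ is a copy of $m$.

The value $m_{\mathbf w}(z_j)$ depends only on $w_1,\dots,w_j$, and it is a Möbius function of $w_j$. Thus $\Lambda:\mathbf w\mapsto(m_{\mathbf w}(z_j))_{j\le n}$ is a deterministic injective local diffeomorphism on $\mathbb C_+^n$. By Lemma 4, it fixes $i\mathbf k$, and its real Jacobian there is $\prod_{j<l}|\varphi_{k_j}(k_l)|^2$.

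For $g$ supported in a sufficiently small neighbourhood of $0$, uniformly over $\mathbf k\in\prod_jU_j$, the expectation on the right of (22) is therefore $\int g(\mathbf v)\rho(\mathbf k;\mathbf v)\,d\mathbf v$, where
$$\rho(\mathbf k;\mathbf v)=\frac{\prod_jq_{z_j}(w_j)}{|\operatorname{Jac}\Lambda(\mathbf w)|}\;\mathbb E\prod_j\big|2k_j\,m_{\mathbf w}'(z_j)-i\big|^2,\qquad \mathbf w=\Lambda^{-1}(i\mathbf k+\mathbf v).$$
The last expectation is over $\widetilde m$ only.

The Schwarz–Pick lemma gives the deterministic bound
$$|m'_{\mathbf w}(z_j)|\le\frac{\operatorname{Im}(ik_j+v_j)}{\operatorname{Im}z_j}.$$
So $\rho$ is jointly continuous, by dominated convergence. Taking an approximate identity for $g$ in (22), we conclude that $\rho_n(\mathbf k)=\rho(\mathbf k;0)$.

*Evaluation.* Let $\mathbf w=i\mathbf k$. By Lemma 4, the reflection coefficient of $m_{\mathbf w}$ is $\widetilde R\prod_j\varphi_{k_j}$, where $\widetilde R$ is that of $\widetilde m$. We have $f=-2ikR/(1+R)$ and $|\varphi_k'(k)|=\kappa/(2|k|y)$. Hence
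$$\big|2k_j\,m'_{\mathbf w}(z_j)-i\big|^2=\frac{\kappa_j^2}{y_j^2}\,|\widetilde R(k_j)|^2\prod_{l\ne j}|\varphi_{k_l}(k_j)|^2 .$$

At $z=k^2$ and $w=ik$, we have $\operatorname{Re}w=-y$, $\eta=2\kappa y$ and $p=2y$. It follows that
$$F_0=4\kappa^2y-\tfrac43y^3=\tfrac43\operatorname{Im}(k^3).$$
By (21), $(\kappa/y)^2q_{k^2}(ik)=\omega(k)$. Since $|\varphi_{k_j}(k_l)|=|\varphi_{k_l}(k_j)|$, this proves (8).

Formula (9) follows from (8) and (6). As $y\downarrow0$, the fraction inside the integral in (9) tends to $1$ and is bounded by $(1+2|k|/\kappa)^2$. Dominated convergence gives
$$y\,\rho_1(\kappa+iy)\to\frac{2\kappa}{\mathcal Z(\kappa^2)}=\frac{2\kappa\,\mathcal N(\kappa^2)}{D}.$$
This completes the proof. ∎

## Appendix

**Proof of Equation (16).** We have $\mathbf eM=\mathbf m$, $ZM=MZ$ and $\dot{\mathbf m}=\mathbf eZ+\mathbf mM$. From (14),
$$\dot K=-K\mathbf e^*\mathbf eK-KM^*-MK,\qquad ZK-KZ^*=K(\mathbf e^*\mathbf m-\mathbf m^*\mathbf e)K .$$
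Put $\xi=\mathbf eZK\mathbf m^*$. The second identity gives $\mathbf mZK\mathbf e^*=\xi^*+\alpha^2-\Gamma P$. Differentiating the definitions, we find
$$\begin{aligned}
\dot P&=-P^2-\alpha^*-\alpha=-G,\\
\dot\alpha&=\delta-\alpha P-\Gamma,\\
\dot\Gamma&=\xi+\xi^*-\alpha\alpha^*,\\
\dot\delta&=-\delta P-\xi-\mathbf mZK\mathbf e^*=-\delta P-\xi-\xi^*-\alpha^2+\Gamma P .
\end{aligned}$$
Therefore
$$\dot\Gamma+\dot\delta+\dot\alpha P=-\alpha\alpha^*-\alpha^2-\alpha P^2=-\alpha G .$$
The remaining terms of $\dot F$ are $\operatorname{Re}\operatorname{tr}\big((\alpha+P^2)\dot P\big)$. Since $G$ is Hermitian,
$$\dot F=-\operatorname{Re}\operatorname{tr}\big((2\alpha+P^2)G\big)=-\operatorname{tr}G^2 .$$

**Proof of Equation (20).** For a row vector $x=(x_0,\dots,x_n)$, put $\hat x_l=(x_l-x_0h_l)/u_l$ for $1\le l\le n$. Block inversion and (19) give
$$xKy^*=p\,x_0\bar y_0+\hat x\widetilde K\hat y^* .$$
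For $x=\mathbf e$ we have $\hat x_l=1$, and for $x=\mathbf m$ we have $\hat x_l=s_l-p$. For $x=(z_0,\dots,z_n)$, the identity
$$(z_l-z_0)h_l=p(m_l-\bar w)-p(w-\bar w)h_l=p\,u_l(s_l-p-\bar w)$$
gives $\hat x_l=z_l+p(s_l-p-\bar w)$.

Write $a_0=p\operatorname{Re}w$ and $\tilde a=\operatorname{Re}\widetilde\alpha$. Then
$$\begin{aligned}
P&=p+\widetilde P, &\operatorname{Re}\alpha&=a_0+\tilde a-p\widetilde P,\\
\Gamma&=\Gamma_0+\widetilde\Gamma-2p\tilde a+p^2\widetilde P,\qquad &\operatorname{Re}\delta&=\operatorname{Re}(\delta_0+\widetilde\delta)+p\tilde a-(p^2+a_0)\widetilde P .
\end{aligned}$$
The contributions of $\Gamma$, $\delta$, $\alpha P$ and $P^3/3$ to $F-F_0-\widetilde F$ are, respectively,
$$-2p\tilde a+p^2\widetilde P,\qquad p\tilde a-(p^2+a_0)\widetilde P,\qquad a_0\widetilde P+p\tilde a-p\widetilde P(p+\widetilde P),\qquad p\widetilde P(p+\widetilde P).$$
Their sum is zero.
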